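\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tn}[1]{\|#1\|_{\mathfrak S_1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Fourier frames and the exact form of Landau's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
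We determine, up to a bounded displacement of the frequencies, all Fourier
frames, Riesz sequences and Riesz bases of exponentials on a zonotope or a
finite union of boxes $S\subset\R^d$, and in particular on any finite union
of intervals. A set can be displaced to a frame exactly when its local
density is at least $|S|+\dv F$ for some vector field $F$ of bounded mean
oscillation, and to a Riesz basis exactly when equality holds. Equivalently,
Landau's density inequality becomes sufficient, the critical density
included, once its error term is measured in the Hardy space $H^1$.
Necessity holds for all polytopes and is derived from Calder\'on's
commutator theorem. Together with recent nonexistence theorems, this settles
the same problem for frames on every convex body in dimensions two and three.
\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\R^d$ be a bounded set of positive measure. The exponentials
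$e^{2\pi i\lambda\cdot\xi}$, $\lambda\in\Lambda\subset\R^d$, form a
\emph{Fourier frame} on $S$ if
\[
A\int_S|g|^2\le\sum_{\lambda\in\Lambda}
\Bigl|\int_S g(\xi)e^{2\pi i\lambda\cdot\xi}\,d\xi\Bigr|^2\le B\int_S|g|^2,
\qquad g\in L^2(S),
\]
for some $A,B>0$. The question of which sets $\Lambda$ have this property
goes back to Duffin and Schaeffer \cite{DS}. When $S$ is an interval,
Ortega-Cerd\`a and Seip \cite{OS} answered it in terms of entire functions
of the Hermite--Biehler class. Their criterion is not geometric, and it is
tied to a single interval. For several intervals or several variables, the
main geometric information has been Landau's necessary density condition
\cite{La}. Our aim is to find the sharp form of that condition and to prove
its converse.

We use the language of sampling. Let $\PW_S$ be the space of
$f\in L^2(\R^d)$ whose Fourier transform
$\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$ vanishes off $S$. Put
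$Q_0=[-\frac12,\frac12)^d$ and
\[
\delta_\Lambda=\sum_{\lambda\in\Lambda}\delta_\lambda,\qquad
\rho_\Lambda=\delta_\Lambda*\one_{Q_0},
\]
so that $\rho_\Lambda(x)$ counts the points in the unit cube centred at $x$.
\emph{All point sets in this paper are assumed to have $\rho_\Lambda$
bounded}, which is equivalent to the upper frame inequality. The restriction
map $\PW_S\to\ell^2(\Lambda)$ is then bounded. The set $\Lambda$ is
\emph{sampling}, \emph{interpolating} or \emph{complete interpolating} for
$S$ according as this map is bounded below, onto, or invertible. These
properties say that the exponentials form a frame, a Riesz sequence, or a
Riesz basis in $L^2(S)$.

A map $\sigma$ between point sets is a \emph{bounded move} if
$\sup|\sigma(\lambda)-\lambda|<\infty$. Two sets are \emph{bounded
displacements} of each other if some bijection between them is a bounded
move. This is the natural equivalence for conditions of density type, and
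such conditions cannot describe the sampling sets themselves. For instance,
$2\Z\times\varepsilon\Z$ is not sampling for the unit square, however small
$\varepsilon$ is.

We shall prove that, for a zonotope or a finite union of boxes $S$,
\emph{a set $\Lambda$ is a bounded displacement of a sampling set if and
only if}
\begin{equation}\label{main}
\int\phi\,\rho_\Lambda\ \ge\ |S|\int\phi\ -\ C\,\|\nabla\phi\|_{H^1}
\qquad\text{\emph{for all }}0\le\phi\in C_c^\infty(\R^d).
\end{equation}
Here $H^1$ is the real Hardy space. Only the measure of $S$ enters, not its
shape. The full statements are Theorems~\ref{T1} and~\ref{T2} in Section~3.
Three subjects meet in their proof.

\medskip\noindent
1) \emph{Landau's inequality.} The lower Beurling density of $\Lambda$ is
$D^-(\Lambda)=\liminf_{r\to\infty}r^{-d}\inf_x\#(\Lambda\cap(x+rQ_0))$.

\begin{quoted}[Landau]\label{A}
If $\Lambda$ is sampling for $S$, then $D^-(\Lambda)\ge|S|$. If $S$ is a
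finite union of intervals, then every interval $I$ contains at least
$|S||I|-C\log(2+|I|)$ points of $\Lambda$.
\end{quoted}

The logarithm cannot be removed, but the inequality is not sufficient, even
after a bounded displacement (see Section~6). Like Landau, we compare the
traces of two operators. Estimating their difference in the trace norm costs
a logarithm. In Section~4 we avoid this loss by writing the difference as a
commutator with a coordinate function. The other factor in that commutator
turns out to be Calder\'on's operator. This gives \eqref{main} for every
polytope.

\medskip\noindent
2) \emph{Riesz bases and bounded mean oscillation.} For $\Lambda\subset\R$,
let $n_\Lambda$ be a primitive of $\delta_\Lambda$. The description of Riesz
bases on an interval \cite{Pa,HNP} reads as follows.

\begin{quoted}[Pavlov; Hru\v s\v cev, Nikol'ski\u\i, Pavlov]\label{B}
A separated set $\Lambda\subset\R$ is complete interpolating for
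$[-\frac12,\frac12]$ if and only if $n_\Lambda(t)-t\in\BMO$ and, on some line
$\Im z=y>0$, the Poisson integral of this function has the form
$\tilde u+v+c$ with $u\in L^\infty$ and $\|v\|_\infty<1/4$.
\end{quoted}

Ortega-Cerd\`a and Seip showed that a sampling set for an interval has a
point in every gap of some complete interpolating set. They deduced Landau's
inequality for an interval from this, Theorem~\ref{B}, and the
John--Nirenberg theorem \cite[\S4]{OS}. That argument is the starting point
of the present paper. For a single interval our theorems can be obtained
from these results and the Fefferman--Stein decomposition of $\BMO$. Kozma
and Lev \cite{KL} and Grepstad and Lev \cite{GL2} carried the $\BMO$
condition over to other spectra in the special case where $\Lambda$ is a
quasicrystal, by a duality which leads back to one interval.

We shall see that the $\BMO$ condition holds for all Riesz bases on all
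polytopes, in the form $\rho_\Lambda=|S|+\dv F$ with $F\in\BMO(\R^d)$. For
our two classes of spectra, it is the only condition that survives bounded
displacement.

\medskip\noindent
3) \emph{Constructions of Riesz bases.} Kozma and Nitzan \cite{KN1,KN2}
proved that Riesz bases of exponentials exist on finite unions of boxes, and
Debernardi and Lev \cite{DL} did so for zonotopes. We need bases whose
discrepancy is an arbitrary prescribed divergence $\dv F$. A function in
$\BMO(\R^d)$ need not have bounded mean oscillation on lines. Nevertheless,
we show in Section~2 that $\dv F$ splits into $d$ terms, each of which is the
derivative of a $\BMO$ function along every line of one coordinate
direction. In Section~5 these one-dimensional pieces are realized by de
Branges' theory, inserted into $\Z^d$, and transferred from the cube to the
other spectra.

\medskip
Some spectra, such as balls and triangles, carry no Riesz basis at all
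\cite{OC,Wa,CZ}. Section~6 shows that \eqref{main} is then replaced by a
strict density inequality. This completes the answer for all convex bodies
when $d\le3$.

\section{Preliminaries on divergences of BMO fields}

A \emph{box} is a product of compact intervals of positive length, and all
cubes have edges parallel to the axes. A \emph{zonotope} is a Minkowski sum
of finitely many segments, with nonempty interior. A \emph{polytope} is a
finite union of convex polytopes. Spectra that differ by a null set are
identified. The notation $a\lesssim b$ means $a\le Cb$. Test functions are
real, and $\omega\ge0$ is a fixed even $C^\infty$ function of integral one,
supported in the unit ball.

We write $\|f\|_{H^1}=\|f\|_1+\sum_j\|R_jf\|_1$, where the $R_j$ are the
Riesz transforms. The Hilbert transform $H$ has multiplier
$-i\operatorname{sgn}\xi$, and $H_j$ is $H$ acting in the variable $x_j$. We
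use the duality of $H^1$ and $\BMO$ and the bound
$\|\mathcal Mf\|_1\lesssim\|f\|_{H^1}$ for the grand maximal function
$\mathcal Mf$; see \cite{FS} or \cite[Chs.~III, IV]{St}.

A measurable function $g\ge0$ is a \emph{Haj\l asz gradient} of $\phi$ if
\[
|\phi(x)-\phi(y)|\le|x-y|\,(g(x)+g(y))\qquad\text{for all }x\ne y .
\]
Parts (a) and (c) of the next lemma are known, from the work of Koskela and
Saksman \cite{KS} and from the atomic decomposition of Hardy--Sobolev spaces
\cite{Str}. Part (b) is related to Uchiyama's theorem on smooth multipliers
that characterize $H^1$ \cite{U}, although the symbols here are not smooth.
We prove all three parts.

\begin{lemma}\label{haj}
Let $\phi\in C_c^\infty(\R^d)$.
\begin{itemize}
\item[(a)] $\phi$ has a Haj\l asz gradient with
$\|g\|_1\lesssim\|\nabla\phi\|_{H^1}$.
\item[(b)] $\phi$ has a Haj\l asz gradient with
$\|g\|_1\lesssim\sum_j(\|\partial_j\phi\|_1+\|H_j\partial_j\phi\|_1)$.
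\item[(c)] If $g$ is a Haj\l asz gradient of $\phi$, then $\phi=\sum_i\psi_i$
in $L^1$, where $\psi_i$ is Lipschitz and vanishes off a cube $Q_i$, and
$\sum_i|Q_i|\Lip\psi_i\lesssim\|g\|_1$.
\end{itemize}
The constants depend only on $d$.
\end{lemma}

\begin{proof}
(a) Let $\phi_r(x)=\int\phi(x-rw)\omega(w)\,dw$. Both $\partial_r\phi_r(x)$
and $\nabla\phi_r(z)$, for $|z-x|\le r$, are averages of $\nabla\phi$ against
normalized bump functions of scale $r$ at $x$. Hence they are
$\lesssim\mathcal M(\nabla\phi)(x)$. Take $r=|x-y|$ and pass from $\phi(x)$
to $\phi(y)$ through $\phi_r(x)$ and $\phi_r(y)$. This shows that
$g=C\mathcal M(\nabla\phi)$ will do.

(b) Apply the one-dimensional case of (a) on every line parallel to an axis,
and add the resulting maximal functions. We get a function $G$ whose
integral is bounded by a constant times the sum in (b), and which satisfies
the Haj\l asz inequality whenever $x-y$ is parallel to an axis.

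Let $Q$ be a cube of side $r$. For $x,y\in Q$ put
$z_j=(y_1,\dots,y_j,x_{j+1},\dots,x_d)$, so that
$|\phi(x)-\phi(y)|\le2r\sum_{j=0}^dG(z_j)$. If $x$ and $y$ are independent
and uniformly distributed in $Q$, then each $z_j$ is uniformly distributed
in $Q$. Therefore
\begin{equation}\label{poin}
\frac1{|Q|^2}\int_Q\int_Q|\phi(x)-\phi(y)|^{1/2}\,dx\,dy
\lesssim\frac{r^{1/2}}{|Q|}\int_QG^{1/2}.
\end{equation}
Fix $x\in Q$, and take cubes $Q=Q^0\supset Q^1\supset\cdots\ni x$ of sides
$2^{-k}r$. Since $|s-t|^{1/2}$ is a metric and $\phi$ is continuous,
\[
\frac1{|Q|}\int_Q|\phi(w)-\phi(x)|^{1/2}dw
\le\sum_{k\ge0}\frac1{|Q^k||Q^{k+1}|}\int_{Q^k}\int_{Q^{k+1}}
|\phi(w)-\phi(w')|^{1/2}\,dw'\,dw .
\]
By \eqref{poin}, this is $\lesssim r^{1/2}M(G^{1/2})(x)$, where $M$ is the
uncentred Hardy--Littlewood operator. Applying the estimate to two points of
a cube of side $|x-y|$, we find that $g=C\,(M(G^{1/2}))^2$ is a Haj\l asz
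gradient. As $M$ is bounded on $L^2$, we have $\|g\|_1\lesssim\|G\|_1$.

(c) Let $\phi\ne0$ vanish off a cube $Q$ of side $r$, and put
$t=\|g\|_1/|Q|$, which we may assume finite. Some point of $3Q\setminus Q$
has $g\le t$, so $|\phi|\lesssim r(g+t)$ on $Q$. It follows that
$g_1=C(g+t)\one_{3Q}$ is a Haj\l asz gradient, and
$\|g_1\|_1\lesssim\|g\|_1$.

Let $\Omega_k=\{g_1>2^k\}$, and choose $k_0$ with $\Omega_{k_0}=3Q$. The
restriction of $\phi$ to the complement of $\Omega_k$ is $2^{k+1}$-Lipschitz.
Extend it to a function $\phi^k$ on $\R^d$ with the same constant. We may
take $\phi^{k_0}=0$, and $\phi^k=\phi$ for all large $k$. Then $\phi$ is the
finite sum of the differences $\phi^{k+1}-\phi^k$, $k\ge k_0$.

The $k$th difference has Lipschitz constant $\lesssim2^k$, and the open set
where it is nonzero lies in $\Omega_k$. Multiply it by a Whitney partition of
unity for that open set. The pieces have Lipschitz constants $\lesssim2^k$
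and live on cubes of total volume $\lesssim|\Omega_k|$. Finally,
$\sum_k2^k|\Omega_k|\le2\|g_1\|_1$.
\end{proof}

\begin{lemma}\label{classB}
For a real function $m\in L^\infty(\R^d)$, the following are equivalent.
\begin{itemize}
\item[(a)] $|\int m\phi|\lesssim|Q|\Lip\phi$ for all cubes $Q$ and all
Lipschitz $\phi$ vanishing off $Q$.
\item[(b)] $|\int m\phi|\lesssim\|\nabla\phi\|_{H^1}$ for all
$\phi\in C_c^\infty$.
\item[(c)] $m=\dv F$ for some vector field $F\in\BMO(\R^d)$.
\end{itemize}
When they hold, there are real $u_j,v_j\in L^\infty$ such that
\begin{equation}\label{split}
\int m\phi=\sum_{j=1}^d\int\bigl(u_j\,H_j\partial_j\phi+v_j\,\partial_j\phi\bigr),
\qquad\phi\in C_c^\infty .
\end{equation}
\end{lemma}

\begin{proof}
Assume (a). By Lemma~\ref{haj}(c), $|\int m\phi|\lesssim\|g\|_1$ for every
Haj\l asz gradient $g$ of $\phi$. Now Lemma~\ref{haj}(a) gives (b), and
Lemma~\ref{haj}(b) gives \eqref{split} by the Hahn--Banach theorem in
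$(L^1)^{2d}$. That (b) implies (c) follows from the Hahn--Banach theorem and
the duality of $H^1$ and $\BMO$. If (c) holds, then
$\int m\phi=-\int(F-F_Q)\cdot\nabla\phi$, where $F_Q$ is the mean of $F$ over
$Q$, and (a) follows.
\end{proof}

We denote by $\B$ the vector space of functions described in
Lemma~\ref{classB}.

We also need a way to disregard bounded moves. Consider real measures $\mu$
with $\sup_x|\mu|(x+Q_0)<\infty$, and identify a bounded function $m$ with
$m\,dx$. Write $\mu\approx\nu$ if
\[
\Bigl|\int\phi\,d(\mu-\nu)\Bigr|\lesssim V(\phi):=
\int_{\R^d}\sup_{|y-x|\le1}|\nabla\phi(y)|\,dx,\qquad\phi\in C_c^\infty .
\]
Replacing the radius $1$ by another radius changes $V$ only by a bounded
factor. The following properties are then immediate.
\begin{itemize}
\item[(R1)] If $\nu$ arises from $\mu$ by moving mass a bounded distance,
then $\mu\approx\nu$. In particular $\mu\approx\mu*\omega$,
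$\delta_\Lambda\approx\rho_\Lambda$, and
$\delta_\Lambda\approx\delta_{\Lambda'}$ if $\Lambda'$ is a bounded
displacement of $\Lambda$.
\item[(R2)] Let $m\in L^\infty$ and $m\approx\mu$. Then $m\in\B$ if and only
if $|\int\phi\,d\mu|\lesssim|Q|\Lip\phi$ for all cubes $Q$ of side at least
$1$ and all Lipschitz $\phi$ vanishing off $Q$. In particular, $m\approx0$
implies $m\in\B$.
\item[(R3)] The space $\B$ and the relation $\approx$ are invariant under
linear changes of variables.
\end{itemize}
For (R2), observe that $V(\phi)\lesssim|Q|\Lip\phi$ on such cubes, while on
smaller cubes condition (a) of Lemma~\ref{classB} holds for every bounded
$m$.

The converse of (R1) for point sets is a marriage argument of the kind used
by Laczkovich \cite{Lz}. A set is \emph{relatively dense} if it meets every
cube of some fixed size. Sampling sets are relatively dense, as one sees by
translating a fixed function.

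\begin{lemma}\label{hall}
Let $X$ and $Y$ be point sets, one of which is relatively dense. Suppose that
$\sum_X\phi\le\sum_Y\phi+CV(\phi)$ whenever $0\le\phi\in C_c^\infty$. Then
there is an injective bounded move $X\to Y$.
\end{lemma}

\begin{proof}
Tile $\R^d$ by half-open cubes of side $r$. For large $r$, the central third
of each tile contains at least $cr^d$ points of the relatively dense set,
with $c>0$ independent of $r$.

Let $X_0\subset X$ be finite, and let $U_0$ be the union of the tiles that
meet $X_0$. Let $U_{i+1}$ consist of $U_i$ and the tiles touching it. If
$U_1\setminus U_0$ has $n$ tiles, then $U_2\setminus U_1$ has at most $3^dn$.
For $i=0,1$ choose a smooth function $0\le\phi_i\le1$ which equals $1$ on
$U_i$, vanishes at distance more than $r/4$ from $U_i$, and has
$|\nabla\phi_i|\lesssim1/r$. Then $V(\phi_i)\lesssim nr^{d-1}$.

If $X$ is relatively dense, then
\[
\#X_0+cnr^d\le\sum_X\phi_1\le\#(Y\cap U_2)+C'nr^{d-1}.
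\]
If $Y$ is relatively dense, then
\[
\#X_0\le\sum_X\phi_0\le\#(Y\cap U_1)-cnr^d+C'nr^{d-1}.
\]
For $r$ large, independently of $X_0$, we obtain $\#X_0\le\#(Y\cap U_2)$ in
both cases. Hall's theorem for locally finite bipartite graphs completes the
proof.
\end{proof}

Three further results will be quoted. The first is from \cite{Ca}.

\begin{quoted}[Calder\'on]\label{C}
Let $a$ be a Lipschitz function on $\R$. The operators with kernels
$(a(t)-a(s))(t-s)^{-2}\one_{|t-s|>\varepsilon}$ have norm at most $C\Lip a$
on $L^2(\R)$, where $C$ is an absolute constant.
\end{quoted}

Let $E$ be an entire function without real zeros such that
$|E(z)|>|E(\bar z)|$ for $\Im z>0$, and put $f^*(z)=\overline{f(\bar z)}$.
The de Branges space $\mathcal H(E)$ consists of the entire functions $f$ for
which $f/E$ and $f^*/E$ lie in $H^2$ of the upper half-plane. Its norm is
$\|f/E\|_{L^2(\R)}$. Write $E=|E|e^{-i\vartheta}$ on $\R$, with $\vartheta$
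continuous. The next result is \cite[Theorem~22]{dB}.

\begin{quoted}[de Branges]\label{D}
For all $\alpha$ modulo $\pi$, with at most one exception, the map
$f\mapsto\bigl(\sqrt{\pi/\vartheta'(\gamma)}\,f(\gamma)/|E(\gamma)|\bigr)_\gamma$
is unitary from $\mathcal H(E)$ onto
$\ell^2(\{\gamma:\vartheta(\gamma)\in\alpha+\pi\Z\})$.
\end{quoted}

The third is \cite[Theorem~2]{KN2}.

\begin{quoted}[Kozma, Nitzan]\label{E}
A finite union of boxes contained in $[0,1]^d$ has a complete interpolating
set contained in $\Z^d$.
\end{quoted}

\section{Main theorems}

\begin{theorem}\label{T1}
Let $S\subset\R^d$ be a zonotope or a finite union of boxes. The following
conditions on $\Lambda$ are equivalent.
\begin{itemize}
\item[(i)] $\Lambda$ is a bounded displacement of a sampling set for $S$.
\item[(ii)] $\int\phi\,(\rho_\Lambda-|S|)\ge-C\|\nabla\phi\|_{H^1}$ for some
$C$ and all $0\le\phi\in C_c^\infty$.
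\item[(iii)] $\rho_\Lambda-|S|\ge\dv F$, in the sense of distributions, for
some $F\in\BMO(\R^d)$.
\item[(iv)] There are a complete interpolating set $\Gamma$ for $S$ and an
injective bounded move $\Gamma\to\Lambda$.
\end{itemize}
The same holds with ``interpolating'' in place of ``sampling'', if
$\rho_\Lambda-|S|$ is replaced by $|S|-\rho_\Lambda$ and the move in
{\rm(iv)} goes from $\Lambda$ to $\Gamma$.
\end{theorem}

\begin{theorem}\label{T2}
For the same sets $S$, the following conditions are equivalent.
\begin{itemize}
\item[(i)] $\Lambda$ is a bounded displacement of a complete interpolating
set for $S$.
\item[(ii)] There is a constant $C$ such that, for every cube $Q$ of side at
least $1$ and every Lipschitz function $\phi$ vanishing off $Q$,
\[
\Bigl|\sum_{\lambda\in\Lambda}\phi(\lambda)-|S|\int\phi\Bigr|
\le C\,|Q|\Lip\phi .
\]
\item[(iii)] $\rho_\Lambda-|S|=\dv F$ for some $F\in\BMO(\R^d)$.
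\end{itemize}
\end{theorem}

By Kantorovich duality, condition (ii) of Theorem~\ref{T2} says that in every
cube the points can be transported to the uniform density $|S|$ at bounded
average cost, if mass may enter and leave through the boundary. When $S$ is
a finite union of intervals, Theorem~\ref{T2}(iii) says that
$n_\Lambda(t)-|S|t\in\BMO$. Theorem~\ref{T1}(iii) then says that
$n_\Lambda(t)-|S|t$ is the sum of a $\BMO$ function and a nondecreasing
function.

Both theorems rest on two propositions, which are proved in Sections~4
and~5.

\begin{proposition}\label{nec}
Let $S$ be any polytope. If $\Lambda$ is sampling for $S$, then
$\rho_\Lambda-|S|\ge m$ for some $m\in\B$. If $\Lambda$ is interpolating,
then $\rho_\Lambda-|S|\le m$ for some $m\in\B$. If $\Lambda$ is complete
interpolating, then $\rho_\Lambda-|S|\in\B$.
\end{proposition}

\begin{proposition}\label{suf}
Let $S$ be a zonotope or a finite union of boxes. For every $m\in\B$ there is
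a complete interpolating set $\Gamma$ for $S$ with
$\delta_\Gamma\approx|S|+m$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T1}]
If $\Lambda'$ is a bounded displacement of $\Lambda$, then
$\rho_\Lambda-\rho_{\Lambda'}\in\B$ by (R1) and (R2). Hence (i) implies (ii)
by Proposition~\ref{nec} and Lemma~\ref{classB}.

Assume (ii), and define on $C_c^\infty$
\[
p(\phi)=\inf_{0\le\psi\in C_c^\infty}
\Bigl(C\|\nabla(\phi-\psi)\|_{H^1}+\int\psi\,(\rho_\Lambda-|S|)\Bigr).
\]
By (ii), $p(\phi)\ge-C\|\nabla\phi\|_{H^1}$, so $p$ is a finite sublinear
functional. Let $\mu\le p$ be linear. The choice $\psi=0$ gives
$|\mu(\phi)|\le C\|\nabla\phi\|_{H^1}$, whence $\mu=\dv F$ with $F\in\BMO$.
The choice $\psi=\phi\ge0$ gives $\mu\le\rho_\Lambda-|S|$. This is (iii).

Assume (iii). The function $m=\dv(F*\omega)$ is bounded, because
$\nabla\omega$ has mean zero, and so $m\in\B$. With $\Gamma$ as in
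Proposition~\ref{suf},
\[
\delta_\Lambda\approx\rho_\Lambda*\omega\ge|S|+m\approx\delta_\Gamma .
\]
Lemma~\ref{hall} now yields (iv).

Finally, assume (iv). Move the image of $\Gamma$ back to $\Gamma$, and move
the remaining points of $\Lambda$ slightly so that no two points coincide.
The new set contains $\Gamma$ and is therefore sampling.

For interpolation, the first three steps are the same with the signs
reversed. The last step holds because a subset of $\Gamma$ is interpolating.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By (R2) and Lemma~\ref{classB}, each of (ii) and (iii) says that
$\rho_\Lambda-|S|\in\B$. This follows from (i) by Proposition~\ref{nec}.
Conversely, Proposition~\ref{suf} with $m=\rho_\Lambda-|S|$ gives a complete
interpolating set $\Gamma$ with $\delta_\Gamma\approx\delta_\Lambda$. By
Lemma~\ref{hall} there are injective bounded moves in both directions. The
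Cantor--Bernstein construction makes a bijection out of pieces of the first
move and of the inverse of the second, and this bijection is a bounded move.
\end{proof}

Note that in both theorems, (i) implies (ii) and (iii) for every polytope.

\section{Landau's inequality and Calder\'on's commutator}

In this section we prove Proposition~\ref{nec}. Fix $\Lambda$, and work in
$\mathfrak H=L^2(\R^d)\oplus\ell^2(\Lambda)$. A bounded function acts on both
summands by multiplication, and operators between the summands are extended
by zero. We write $P_X$ for the Fourier multiplier on $L^2(\R^d)$ with symbol
$\one_X$, and $\Tn{\cdot}$ for the trace norm.

Let $\A$ be the set of bounded operators $A$ on $\mathfrak H$ with the
following property. For each $\chi_0\in C_c^\infty$ there is a constant $C$
such that
\[
\Tn{[A,\chi]}\le Cr^{d-1}\qquad\text{whenever }
\chi(x)=\chi_0\Bigl(\frac{x-x_0}r\Bigr),\quad x_0\in\R^d,\ r\ge1 .
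\]
This is an algebra containing the identity. It is closed under adjoints, and
also under inverses, since $[A^{-1},\chi]=-A^{-1}[A,\chi]A^{-1}$.

Estimates like those of the next lemma are standard in the theory of
Szeg\H o asymptotics; compare \cite{So}.

\begin{lemma}\label{alg}
Let $X$ be a polytope and $\beta$ a Schwartz function, and put
$\mathcal Rf=(f*\beta)|_\Lambda$.
\begin{itemize}
\item[(a)] $P_X\in\A$, and $P_X\phi$ is of trace class for every bounded
$\phi$ of compact support.
\item[(b)] If $\phi$ is Lipschitz and vanishes off a cube $Q$ of side at
least $1$, then $\Tn{[\mathcal R,\phi]}\lesssim|Q|\Lip\phi$. In particular,
$\mathcal R\in\A$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may take $x_0=0$. On the Fourier side, $[P_X,\chi]$ has the kernel
$(\one_X(\xi)-\one_X(\eta))\hat\chi(\xi-\eta)$. Split it into blocks by means
of the cubes $I_k=(k+Q_0)/r$, $k\in\Z^d$. The block of $\hat\chi(\xi-\eta)$
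on $I_k\times I_{k-n}$ is unitarily equivalent to the operator on $L^2(Q_0)$
with kernel $\hat\chi_0(n+s-t)$. This kernel and all its derivatives decay
rapidly in $n$. Expanding it in a Fourier series after a smooth cut-off, we
see that the trace norm is $\lesssim(1+|n|)^{-2d-1}$.

The corresponding block of the commutator has at most twice this trace norm.
It vanishes unless $I_k$ lies within $C(1+|n|)/r$ of $\partial X$, and for
given $n$ this leaves $\lesssim r^{d-1}(1+|n|)^d$ values of $k$. Summing over
$k$ and $n$, we get $P_X\in\A$.

For the second assertion, choose $\chi\in C_c^\infty$ equal to $1$ on the
support of $\phi$, and a Schwartz function $\kappa$ with $\hat\kappa=1$ on
$X$. Then $P_X\phi=P_XK\phi$, where $K$ has the Schwartz kernel
$\kappa(x-y)\chi(y)$ and is of trace class.

(b) The commutator is a sum of rank one operators, one for each
$\lambda\in\Lambda$. The norm of each is the $L^2$ norm of
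$(\phi(x)-\phi(\lambda))\beta(\lambda-x)$, which is
$\lesssim(1+\dist(\lambda,Q))^{-d-1}\Lip\phi$. These numbers add up to
$\lesssim|Q|\Lip\phi$.
\end{proof}

The following estimate is the heart of the matter. It concerns the trace,
and not the trace norm.

\begin{lemma}\label{key}
Let $S$ be a polytope, and let $A\in\A$ satisfy $A=P_BAP_B$ for some cube
$B$. If $\phi$ is Lipschitz and vanishes off a cube $Q$ of side $r\ge1$, then
\[
|\tr(A[P_S,\phi])|\lesssim|Q|\Lip\phi ,
\]
with a constant independent of $Q$ and $\phi$.
\end{lemma}

\begin{proof}
Normalize so that $\Lip\phi=1$; then $|\phi|\le r$. All the traces below
exist by Lemma~\ref{alg}(a), since $A=AP_B$ and $P_B$ commutes with Fourier
multipliers.

By linearity we may assume that $S$ is convex. Then $P_S=P_1\cdots P_N$,
where the symbols of the $P_i$ are indicators of half-spaces. By the Leibniz
rule and cyclicity of the trace,
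\[
\tr(A[P_S,\phi])=\sum_i\tr(A_i[P_i,\phi]),\qquad
A_i=P_{i+1}\cdots P_N\,A\,P_1\cdots P_{i-1}.
\]
Each $P_BP_j$ belongs to $\A$ by Lemma~\ref{alg}(a), so $A_i$ satisfies the
same hypotheses as $A$. It is therefore enough to estimate $\tr(A[P,\phi])$,
where $P$ corresponds to a single half-space $\{\xi\cdot n>c\}$, $|n|=1$.

Use orthogonal coordinates $x=(t,x')$ with $t=n\cdot x$. On each line
$x'=\mathrm{const}$ we have
$P=\frac12I+\frac i2e^{2\pi ict}He^{-2\pi ict}$. Thus $[P,\phi]$ acts on that
line with the bounded kernel
\[
k(t,s)=\frac i{2\pi}\,e^{2\pi ic(t-s)}\,\frac{\phi(s,x')-\phi(t,x')}{t-s}.
\]
By Theorem~\ref{C}, the operators acting line by line with kernels
$k(t,s)(t-s)^{-1}\one_{|t-s|>\varepsilon}$ are bounded on $L^2(\R^d)$ by an
absolute constant. Let $\mathcal C$ be a weak limit point of these operators
as $\varepsilon\to0$.

Fix $\chi_0,\eta_0\in C_c^\infty$ such that $\chi_0=1$ on $Q_0$ and
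$\eta_0(x)=n\cdot x$ on the support of $\chi_0$. With $x_0$ the centre of
$Q$, put
\[
\chi(x)=\chi_0\Bigl(\frac{x-x_0}r\Bigr),\qquad
\eta(x)=r\,\eta_0\Bigl(\frac{x-x_0}r\Bigr).
\]
On the support of $\chi$, the function $\eta$ equals $t$ plus a constant.
Comparing kernels, we find that
$[\eta,\chi\mathcal C\chi]=\chi[P,\phi]\chi$. Since $\chi\phi=\phi$, this
gives
\begin{equation}\label{three}
[P,\phi]=[\eta,\chi\mathcal C\chi]+(1-\chi)P\phi-\phi P(1-\chi).
\end{equation}

In the first term we move the commutator onto $A$:
\[
|\tr(A[\eta,\chi\mathcal C\chi])|=|\tr([A,\eta]\,\chi\mathcal C\chi)|
\lesssim\Tn{[A,\eta]}\lesssim r\cdot r^{d-1}.
\]
For the other two terms, use the identity
\[
P_B(1-\chi)P\phi=[P_BP,\chi]\phi-[P_B,\chi]P\phi .
\]
It shows that this operator, and hence its adjoint $\phi P(1-\chi)P_B$, has
trace norm $\lesssim r^{d-1}\|\phi\|_\infty\le r^d$. As $A=P_BAP_B$, the last
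two terms of \eqref{three} also contribute $\lesssim r^d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nec}]
Choose $\beta$ with $\hat\beta\in C_c^\infty$ and $\hat\beta=1$ on $S$, and
let $B$ be a cube containing the support of $\hat\beta$. Then
$T=\mathcal RP_S\in\A$ is the restriction map from $\PW_S$ to
$\ell^2(\Lambda)$. Let $J$ be the projection of $\mathfrak H$ onto
$L^2(\R^d)$. Put
\[
T'=(T^*T+I-P_S)^{-1}T^*\qquad\text{or}\qquad T'=T^*(TT^*+J)^{-1},
\]
according as $\Lambda$ is sampling or interpolating. In either case
$T'\in\A$ and $T'=P_ST'$. Moreover, $TT'$ and $T'T$ are the orthogonal
projections onto the ranges of $T$ and $T^*$.

Let $p(\lambda)\in[0,1]$ be the diagonal entries of $TT'$. Let
$q=\sum_k|f_k|^2$, where $\{f_k\}$ is an orthonormal basis for the range of
$T'T$. This range lies in $\PW_S$, so $0\le q\le|S|$. If $\Lambda$ is
sampling, then $q=|S|$. If $\Lambda$ is interpolating, then $p=1$.

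Let $\phi$ be Lipschitz and vanish off a cube $Q$ of side at least $1$. The
operators $\phi T$ and $T\phi$ are of trace class, and
\begin{align*}
\sum_\lambda p(\lambda)\phi(\lambda)-\int q\phi
&=\tr(\phi TT')-\tr(T'T\phi)=\tr(T'[\phi,T])\\
&=\tr(T'[\phi,\mathcal R]P_S)+\tr(T'\mathcal R\,[\phi,P_S]).
\end{align*}
The first term on the last line is $\lesssim|Q|\Lip\phi$ in modulus, by
Lemma~\ref{alg}(b). So is the second, by Lemma~\ref{key} with
$A=T'\mathcal R$. In view of (R1) and (R2),
\[
m=\sum_\lambda p(\lambda)\one_{\lambda+Q_0}-q\ \in\ \B .
\]
All three assertions follow from the stated properties of $p$ and $q$.
\end{proof}

The link with the John--Nirenberg theorem found in \cite{OS} now extends to
all polytopes. It shows that the logarithm in Landau's inequality is needed
only for exceptional positions of the cube.

\begin{corollary}\label{jn}
Let $\Lambda$ be sampling for a polytope $S$, and put
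$\Delta(Q)=|S||Q|-\#(\Lambda\cap Q)$. There are $c,C>0$ such that, for all
cubes $Q$ of side $r\ge1$,
\[
\frac1{r^d}\int_{[0,r]^d}\exp\Bigl(\frac{c\,\Delta(Q+y)}{r^{d-1}}\Bigr)dy\le C .
\]
In particular, $\Delta(Q)\le Cr^{d-1}\log 2r$.
\end{corollary}

\begin{proof}
By Proposition~\ref{nec}, $\rho_\Lambda*\omega\ge|S|+\dv F$ with $F$ smooth
and in $\BMO$. The integral of $\rho_\Lambda*\omega$ over $Q+y$ differs from
$\#(\Lambda\cap(Q+y))$ by $O(r^{d-1})$. The divergence theorem therefore
gives
\[
\Delta(Q+y)\le Cr^{d-1}+\int_{\partial Q}|F(x+y)-F_{3Q}|\,d\sigma(x).
\]
Apply Jensen's inequality on $\partial Q$, integrate in $y$, and use the
John--Nirenberg inequality \cite{JN} on $3Q$. For the last assertion,
restrict the integral to $y\in[0,1]^d$, where
$\Delta(Q+y)\ge\Delta(Q)-Cr^{d-1}$.
\end{proof}

\section{Riesz bases with prescribed discrepancy}

We turn to Proposition~\ref{suf}. Call a polytope \emph{flexible} if the
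conclusion of that proposition holds for it. By (R3), this property is
invariant under affine maps. By the \emph{bounds} of a complete interpolating
set we mean the norms of the restriction map and of its inverse.

We begin on the line, where it is essential that all constants be uniform.
If $u$ and $u''$ are bounded, then so is the function
\begin{equation}\label{half}
Hu'(t)=\frac1{2\pi}\int_\R\frac{2u(t)-u(t+s)-u(t-s)}{s^2}\,ds .
\end{equation}
As in \cite[\S5]{OS}, we use the phase of a function $E$ with
$|E(z)|$ comparable to $e^{\pi\Im z}$ in the upper half-plane.

\begin{lemma}\label{line}
Let $u\in C^2(\R)$ be real, with $\|u\|_\infty+\|u''\|_\infty\le M$. There is
a complete interpolating set $\Sigma$ for $[-\frac12,\frac12]$ such that
\[
\Bigl|\sum_{\Sigma}\phi-\int\phi\,(1+Hu')\Bigr|\le C\|\phi'\|_1,
\qquad\phi\in C_c^\infty(\R).
\]
The constant $C$ and the bounds of $\Sigma$ are controlled by $M$ alone.
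\end{lemma}

\begin{proof}
All constants in this proof depend only on $M$. Let $\psi$ be holomorphic in
the upper half-plane, with real part the Poisson integral of $u$. Then
$\psi'$ is the Poisson integral of the bounded function $u'+iHu'$. Hence
$\psi$ is Lipschitz up to the boundary, and $h=\Im\psi|_\R$ satisfies
$h'=Hu'$.

For $y_0\ge1$ put $g(z)=\exp(-\pi\psi(z+iy_0))$. Then
$e^{-\pi M}\le|g|\le e^{\pi M}$ for $\Im z>-y_0$. By Cauchy's estimate,
$|g'|\lesssim1/y_0$ for $\Im z\ge0$. Fix $\kappa$ with
$\hat\kappa\in C_c^\infty(-\frac14,\frac14)$ and $\hat\kappa(0)=1$, and set
\[
G(z)=\int_\R g(t)\kappa(z-t)\,dt .
\]
This function is entire, and $|G(z)|\lesssim e^{\pi|\Im z|/2}$. For
$\Im z\ge0$, a shift of the contour gives $G(z)=\int g(z-t)\kappa(t)\,dt$, so
that $|G-g|+|G'|\lesssim1/y_0$ there. Fix $y_0=y_0(M)$ so large that
\[
|G/g-1|\le\tfrac12\quad\text{and}\quad|G'/G|\le1\qquad\text{for }\Im z\ge0 .
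\]

Let $E(z)=e^{-i\pi z}G(z)$. The function $E^*/E$ is holomorphic in the upper
half-plane, unimodular on $\R$, and $O(e^{-3\pi\Im z/2})$. So its modulus is
less than $1$ there, and Theorem~\ref{D} applies to $E$. Since $G$ and $1/G$
are bounded in the upper half-plane, $\mathcal H(E)$ consists of the entire
$f$ for which $e^{i\pi z}f$ and $e^{i\pi z}f^*$ lie in $H^2$. In other words,
$\mathcal H(E)=\PW_{[-1/2,1/2]}$, with equivalent norms.

The phase $\vartheta(t)=\pi t-\arg G(t)$ satisfies
\[
\pi-1\le\vartheta'\le\pi+1,\qquad
\vartheta(t)=\pi\,(t+h(t))+\mathrm{const}+O(1).
\]
By Theorem~\ref{D}, a suitable set $\Sigma=\{\vartheta\in\alpha+\pi\Z\}$ is
complete interpolating, with bounds controlled by $M$. Finally,
$n_\Sigma(t)=t+h(t)+\mathrm{const}+O(1)$, and an integration by parts gives
the inequality.
\end{proof}

The next lemma isolates the induction step of Debernardi and Lev \cite{DL}.

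\begin{lemma}\label{peel}
Let $X\subset\R^d$ be bounded and measurable, let $\tau\ne0$, and put
\[
X'=X\cap(X-\tau),\qquad X''=X\setminus X',\qquad
\Pi=\{x:\tau\cdot x\in\Z\}.
\]
Suppose that $\Gamma'$ is complete interpolating for $X'$ and that
$\Gamma''\subset\Pi$ is complete interpolating for $X''$. Then the points of
$\Gamma'$ can be moved off $\Pi$, each by at most $1$, so that
$\Gamma'\cup\Gamma''$ becomes complete interpolating for $X$. The bounds of
the union are controlled by $X$, $\tau$ and the bounds of $\Gamma'$ and
$\Gamma''$.
\end{lemma}

\begin{proof}
Moving each point of $\Gamma'$ by at most $\varepsilon$ changes the
restriction map by $O(\varepsilon)$ in norm, by the Plancherel--P\'olya
inequality for $\nabla f$. We may therefore assume that
$\dist(\Gamma',\Pi)\ge\varepsilon$, where $\varepsilon>0$ depends only on the
stated data. Then $s(x)=1-e^{2\pi i\tau\cdot x}$ vanishes on $\Gamma''$ and
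is bounded away from zero on $\Gamma'$.

The map $(g,h)\mapsto g+sh$ is an isomorphism of $\PW_{X''}\oplus\PW_{X'}$
onto $\PW_X$. Indeed, it takes $w=\hat g+\hat h\in L^2(X)$ to
$w-(\one_{X'}w)(\cdot-\tau)$, which is the identity minus a nilpotent
operator. In the variables $(g,h)$, the restriction map is
\[
(g,h)\mapsto\bigl(g|_{\Gamma''},\ g|_{\Gamma'}+sh|_{\Gamma'}\bigr).
\]
It is triangular, with invertible diagonal blocks.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{suf}]
We treat the cube first, and reduce the other cases to it.

\smallskip
\emph{Step 1. The cube $Q_0$ is flexible.} Let $m\in\B$, and take $u_j,v_j$
as in \eqref{split}. Convolve $m$, $u_j$ and $v_j$ with $\omega$. By (R1),
this does not change the class of $m$ modulo $\approx$. Now each $u_j$ has
bounded derivatives of all orders, and $m_j=H_j\partial_ju_j$ is bounded by
\eqref{half}. Since $H_j\partial_j$ is symmetric and
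$\|\nabla\phi\|_1\le V(\phi)$, formula \eqref{split} gives
$m\approx m_1+\dots+m_d$.

Let $\mathcal L_j$ be the family of lines parallel to the $j$th axis that
pass through points of $2\Z^d$. Each $L\in\mathcal L_j$ is the axis of a tube
whose cross-section is a $(d-1)$-dimensional cube of side $2$, and these
tubes tile $\R^d$. Parametrize $L$ by $t=x_j$, and let $u_L(t)$ be the
integral of $u_j$ over the cross-section at $t$. (If $d=1$, then $u_L=u_1$.)
The functions $u_L$ and $u_L''$ are bounded uniformly in $L$. Projecting each
tube onto its axis carries $m_j\,dx$ to the measure that equals $Hu_L'\,dt$
on each $L\in\mathcal L_j$. By (R1),
\begin{equation}\label{onlines}
m\approx\sum_{j=1}^d\sum_{L\in\mathcal L_j}(Hu_L')\,dt\big|_L .
\end{equation}

Apply Lemma~\ref{line} to $u_L(2t)$ and dilate the resulting set by $2$. This
gives a complete interpolating set for an interval of length $1/2$. Combine
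it with $2\Z$ by Lemma~\ref{peel}, taking $X=[-\frac12,\frac12]$ and
$\tau=\frac12$. We obtain a set $\Sigma_L\subset L\setminus2\Z^d$ with the
following two properties, both uniform in $L$. First,
$\Sigma_L\cup(L\cap2\Z^d)$ is complete interpolating for
$[-\frac12,\frac12]$ on the line $L$. Second,
\begin{equation}\label{disc}
\Bigl|\sum_{\Sigma_L}\phi-\int_L\phi\,(\tfrac12+Hu_L')\,dt\Bigr|
\lesssim\int_L|\nabla\phi|\,dt .
\end{equation}

Let $O_L=L\cap(\Z^d\setminus2\Z^d)$. Two different lines can meet only at a
point of $2\Z^d$, so the sets $O_L\cup\Sigma_L$ are pairwise disjoint. Define
$\Gamma$ by removing every $O_L$ from $\Z^d$ and putting $\Sigma_L$ in its
place.

A function $f\in\PW_{Q_0}$ corresponds to an arbitrary sequence
$f|_{\Z^d}\in\ell^2$. Its restriction to $L$ lies in $\PW_{[-1/2,1/2]}$ and
is determined by the values on $L\cap\Z^d$. By the first property of
$\Sigma_L$,
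\[
f|_{\Sigma_L}=A_L\bigl(f|_{O_L}\bigr)+B_L\bigl(f|_{L\cap2\Z^d}\bigr),
\]
where $A_L$ is invertible and $A_L$, $A_L^{-1}$, $B_L$ are uniformly bounded.
Each point of $2\Z^d$ belongs to $\Gamma$ and lies on exactly $d$ of the
lines. Hence the map $f|_{\Z^d}\mapsto f|_\Gamma$ is bounded and triangular,
with invertible diagonal blocks. Thus $\Gamma$ is complete interpolating for
$Q_0$.

Inequality \eqref{disc} also holds with $O_L$ in place of $\Sigma_L$ and $0$
in place of $u_L$. Moreover, $\sum_L\int_L|\nabla\phi|\,dt\lesssim V(\phi)$.
Subtracting, summing over $L$, and using \eqref{onlines}, we get
$\delta_\Gamma-\delta_{\Z^d}\approx m$. That is, $\delta_\Gamma\approx1+m$.

\smallskip
\emph{Step 2. Transfer.} Let $X$ be a polytope, and use the notation of
Lemma~\ref{peel}. We claim that \emph{$X$ is flexible if $X'$ is flexible and
$X''$ has a complete interpolating set $\Gamma''\subset\Pi$.}

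Indeed, $X''$ is a polytope, so $m''=\rho_{\Gamma''}-|X''|\in\B$ by
Proposition~\ref{nec}. Given $m\in\B$, choose a complete interpolating set
$\Gamma'$ for $X'$ with $\delta_{\Gamma'}\approx|X'|+m-m''$. Lemma~\ref{peel}
and (R1) then give the required set for $X$.

\smallskip
\emph{Step 3. Zonotopes.} We use induction on the dimension and on the number
of segments. Intervals and parallelepipeds are flexible by Step~1. Any other
zonotope has the form $S=Z+[0,\tau]$, where $Z$ is a zonotope in $\R^d$ with
fewer segments. After a linear change of variables, $\tau$ is the last
coordinate vector.

Looking at each line parallel to $\tau$, we see that $S'=Z$ and
\[
S''=\{(\xi',\xi_d):\xi'\in Y,\ b(\xi')<\xi_d\le b(\xi')+1\}.
\]
Here $Y$ is the projection of $Z$ to $\R^{d-1}$, and $b(\xi')$ is the top of
$Z$ above $\xi'$. The zonotope $Y$ has a complete interpolating set $\Sigma$,
by induction. The exponentials with frequencies in $\Sigma\times\Z$ form a
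Riesz basis on $Y\times[0,1)$. They have period $1$ in $\xi_d$, so they also
form a Riesz basis on $S''$. Since $\Sigma\times\Z\subset\Pi$, Step~2
applies.

\smallskip
\emph{Step 4. Finite unions of boxes.} Choose a vector $\theta$ with positive
coordinates such that $\theta\cdot\xi$ attains its maximum and its minimum on
$S$ at unique points $\xi^+$ and $\xi^-$. Near these points, $S$ coincides
with $\xi^+-[0,\infty)^d$ and with $\xi^-+[0,\infty)^d$, respectively. Let
$e=(1,\dots,1)$ and
\[
\tau=\xi^+-\xi^--\varepsilon e ,
\]
where $\varepsilon>0$ is small and no coordinate of $\tau$ vanishes.

If $\xi$ and $\xi+\tau$ lie in $S$, then the nonnegative numbers
$\theta\cdot(\xi-\xi^-)$ and $\theta\cdot(\xi^+-\xi-\tau)$ have sum
$\varepsilon\,\theta\cdot e$. So $\xi$ is near $\xi^-$ and $\xi+\tau$ is near
$\xi^+$. It follows that $S'=\xi^-+[0,\varepsilon]^d$, which is flexible.
Furthermore, $2\,\theta\cdot\tau>\theta\cdot(\xi^+-\xi^-)$. Hence no two
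points of $S''$ differ by a nonzero integer multiple of $\tau$.

It remains to find a complete interpolating set for $S''$ inside $\Pi$. For
this we adapt the folding argument of \cite{KN1,KN2}. After a diagonal change
of variables we have $\tau=e$. For $\xi\in[0,1)^d$ put
\[
N(\xi)=\{k\in\Z^d:\xi+k\in S''\},\qquad X_n=\{\xi:\#N(\xi)\ge n\}.
\]
The sets $X_n$ are finite unions of boxes, up to null sets, and only finitely
many of them are not null. By Theorem~\ref{E}, each of those has a complete
interpolating set $\Gamma_n\subset\Z^d$.

Only finitely many sets $N(\xi)$ occur, and two distinct points of the same
$N(\xi)$ never differ by a vector parallel to $e$. We can therefore choose
$a\perp e$ so that the numbers $e^{2\pi ia\cdot k}$, $k\in N(\xi)$, are
distinct for every $\xi$. Let
\[
\Gamma''=\bigcup_{n\ge1}\bigl(\Gamma_n+(n-1)a\bigr)\subset\Pi .
\]
For $f\in\PW_{S''}$ and $\gamma\in\Z^d$ we have
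\[
f(\gamma+(n-1)a)=\int_{[0,1)^d}F_n(\xi)e^{2\pi i\gamma\cdot\xi}\,d\xi,
\qquad
F_n(\xi)=\sum_{k\in N(\xi)}\hat f(\xi+k)\,e^{2\pi i(n-1)a\cdot(\xi+k)} .
\]
For each $\xi$, the values $F_n(\xi)$ with $n\le\#N(\xi)$ are obtained from
the values $\hat f(\xi+k)$ by a Vandermonde matrix, whose inverse is bounded
uniformly in $\xi$. So $f\mapsto(F_n|_{X_n})_n$ is an isomorphism of
$\PW_{S''}$ onto $\bigoplus_nL^2(X_n)$. Off $X_n$, the function $F_n$ depends
boundedly on the functions $F_i|_{X_i}$ with $i<n$. In these variables the
restriction map to $\Gamma''$ is triangular, and its diagonal blocks are
invertible by the choice of the $\Gamma_n$. Hence $\Gamma''$ is complete
interpolating for $S''$, and Step~2 finishes the proof.
\end{proof}

\section{Convex bodies and examples}

Two recent results, neither of which was used above, allow us to pass from
zonotopes to other convex bodies. The first is from \cite{EV}.

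\begin{quoted}[Enstad, van Velthoven]\label{F}
If $S$ has a separated sampling set $\Lambda$ with $D^-(\Lambda)=|S|$, then
$S$ has a complete interpolating set.
\end{quoted}

The second is \cite[Theorem~1.1]{CZ}. It extends the nonexistence theorems
for balls and triangles of Ortega-Cerd\`a \cite{OC} and Wan \cite{Wa}.

\begin{quoted}[Chen, Zheng]\label{G}
A convex body in $\R^d$, $d\ge2$, that has a complete interpolating set is a
centrally symmetric polytope with centrally symmetric facets.
\end{quoted}

For $d\le3$, such a polytope is a zonotope \cite[\S7.3]{Zi}.

\begin{corollary}\label{convex}
Let $S$ be a convex body in $\R^d$, $d\le3$, or a ball in any dimension. A
set $\Lambda$ is a bounded displacement of a sampling set for $S$ if and only
if
\begin{itemize}
\item[(a)] inequality \eqref{main} holds, in case $S$ is a zonotope;
\item[(b)] $D^-(\Lambda)>|S|$, in all other cases.
\end{itemize}
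\end{corollary}

\begin{proof}
Case (a) is contained in Theorem~\ref{T1}. In case (b), $S$ has no complete
interpolating set, by Theorem~\ref{G}. A sampling set can be made separated
by an arbitrarily small displacement, and it then remains sampling. Since
$D^-$ is invariant under bounded displacement, Theorems~\ref{A} and~\ref{F}
show that $D^-(\Lambda)>|S|$ is necessary.

Conversely, let $D^-(\Lambda)>|S|$. Choose a finite union of boxes
$S_1\supset S$ with $|S_1|<D^-(\Lambda)$. Average $\delta_\Lambda$ over the
tiles of a tiling by large cubes. This gives a bounded function $w\ge|S_1|$
with $w\approx\rho_\Lambda$. Hence
$\rho_\Lambda-|S_1|\ge\rho_\Lambda-w\in\B$. By Theorem~\ref{T1}, $\Lambda$ is
a bounded displacement of a sampling set for $S_1$, and such a set is also
sampling for $S$.
\end{proof}

Two examples show how \eqref{main} differs from Landau's inequality. Let $S$
be any zonotope or finite union of boxes of measure $1$, and put
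\[
\Lambda_0=\Z\setminus\{2^k:k\ge1\},\qquad
\Lambda_1=\Lambda_0\cup\{\tfrac12-2^k:k\ge1\}.
\]
The set $\Lambda_0\times\Z^{d-1}$ satisfies
$\Delta(Q)\lesssim r^{d-1}\log2r$ for all cubes of side $r\ge1$.
Nevertheless, \emph{no bounded displacement of it is sampling for $S$}. To
see this, take $\phi(x)=\phi_0(x/r)$, where $0\le\phi_0\in C_c^\infty$ equals
$1$ near the origin. Then $\|\nabla\phi\|_{H^1}=Cr^{d-1}$, while
$\int\phi\,(1-\rho_{\Lambda_0\times\Z^{d-1}})\gtrsim r^{d-1}\log r$.

On the other hand, $n_{\Lambda_1}(t)-t=-\log_2(1+|t|)+O(1)$ belongs to
$\BMO$. By Theorem~\ref{T2}, $\Lambda_1\times\Z^{d-1}$ \emph{is a bounded
displacement of a complete interpolating set for $S$}. The cubes $[0,r]^d$
then show that the logarithm in Corollary~\ref{jn} is attained for each of
these spectra.

We close with two limitations. First, the theorems do not decide whether a
given set is itself sampling. Even for an interval this depends on finer
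information. For example, the sets in \cite[Theorem~2(ii)]{OS} satisfy
\eqref{main} without being sampling. Second, Proposition~\ref{nec} holds for
all polytopes, but Proposition~\ref{suf} has been proved only for two classes
of them. We do not know whether every polytope with a Riesz basis of
exponentials is flexible, for instance every polytope that multi-tiles with a
lattice \cite{GL1}. For any flexible polytope, the proofs of
Theorems~\ref{T1} and~\ref{T2} apply without change.

\end{document}
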